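\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Rem}[Theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\msA}{\mathscr{A}}
\newcommand{\msF}{\mathscr{F}}
\newcommand{\msK}{\mathscr{K}}
\newcommand{\e}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}

\begin{document}

\title{The groupoid of quantum $SU(r,s)$ in the von Neumann algebraic setting}
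\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a coideal of a compact quantum group which is a finite direct sum of type $I$ factors, we attach a von Neumann algebra with a non-unital coproduct, and we give a condition under which it has a two-sided invariant weight. We also establish a quantum $QR$-decomposition relative to an indefinite hermitian form. Together these results integrate the FRT Hopf $*$-algebra of $SU(r,s)$, for all $r,s\geq1$ and $0<q<1$, to a unimodular measured quantum groupoid whose base is the finite set of orderings of the signature. This extends to arbitrary rank the solution for $SU(1,1)$ due to Korogodsky, Woronowicz, Koelink and Kustermans.
\end{abstract}

\maketitle

\section*{Introduction}

Let $SU(r,s)$ be the group of complex matrices of determinant one which preserve a hermitian form of signature $(r,s)$, and put $N=r+s$. Write the form as a diagonal matrix $\e$ of signs. For $0<q<1$, the regular functions on $SU(r,s)$ then deform to a Hopf $*$-algebra \cite{FRT89}, namely $\mcO_q(SL(N))$ with the involution for which the generating matrix satisfies $g^*\e g=\e$. It is a long-standing problem to \emph{integrate} this Hopf $*$-algebra. One wants the entries of $g$ to be closed operators affiliated with an operator algebra, and one wants this operator algebra to have Haar weights and a coassociative coproduct extending the algebraic one. We obtain such an integration for all $r$ and $s$.

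The case of $SU(1,1)$ shows what can be hoped for. Woronowicz proved that the problem has no solution in its literal form, since tensor products of representations lack the required self-adjoint extensions \cite{Wor91}. Korogodsky observed that the obstruction disappears when a second connected component is added to the group \cite{Kor94}. After further work by Woronowicz, Koelink and Kustermans constructed the resulting locally compact quantum group by means of basic hypergeometric functions \cite{KK03}. De Commer later recovered it from the action of quantum $SU(2)$ on the quantum projective plane \cite{DC11b}. To our knowledge, no case with $r,s\geq 1$ and $N\geq3$ has been treated.

Korogodsky's second component consists of the isometries between the forms $(+,-)$ and $(-,+)$. Accordingly we use the set $I$ of all $\binom{N}{r}$ orderings of the signature, together with the spaces
\[
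SU(\e,\eta)=\{g\in SL(N,\C)\mid g^*\e g=\eta\},\qquad \e,\eta\in I.
\]
These form a transitive groupoid with isotropy group $SU(r,s)$. Our main result, Theorem \ref{TheoMain}, is that its FRT-quantization integrates to a measured quantum groupoid in the sense of \cite{Les07,Eno08}. The coordinate algebras are represented faithfully and self-adjointly, and the Haar weight has an explicit density. We stress that the outcome is a groupoid. The projections labelling its objects are not central, so it cannot be cut down to a single object, in agreement with \cite{Wor91}.

Our method comes from the work of De Commer and Flor\'e on quantum $GL(N,\C)$ \cite{DCF}. They control an unbounded quantum matrix $X$ through the reflection equation algebra generated by $X^*X$. The conditional expectation onto the center of this algebra is computed by Weyl's character formula, and quantum Cholesky and $QR$-decompositions lead back to $X$. The algebra $\mcO_q(SL(N))$ has trivial center, so it has no such control of its own. We therefore start from a \emph{bounded indefinite} solution $Z$ of the reflection equation. The formula for the conditional expectation shows that the leading minors of $Z$ are injective, and this gives a factorization $Z=T^*\e T$ with $T$ triangular and unbounded. With $U$ the generating matrix of quantum $SU(N)$, we then find $g$ from an indefinite $QR$-decomposition
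\[
TU=gT',\qquad U^*ZU=T'^*\eta T'.
\]
The matrix $g$ acts on a multiplicity space for a bounded coaction. This provides the correct domains, and it makes coassociativity automatic.

Several ingredients have precedents. The idea of producing non-compact quantum groups from actions of compact ones on type $I$ factors is De Commer's \cite{DC11a,DC11b}, and Enock has a general construction of measured quantum groupoids from actions \cite{Eno12}. Our first two sections are a direct treatment of a special case of these ideas. Sign-twisted Cholesky decompositions and their highest weight modules occur in \cite{DC13,DCM24}, and we prove the case we need. The main new steps are the indefinite $QR$-decomposition with its domain theory, and the resulting identification with quantum $SU(r,s)$. Other operator algebraic quantizations of real groups use coideals \cite{DC24} or totally positive parts of split groups \cite{DCJM26}. They do not integrate the Hopf $*$-algebras considered here.

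The first two sections contain the general theory. In the \emph{first section} we construct the von Neumann algebra and its coproduct, and in the \emph{second section} its invariant weight. The other two sections concern $SU(r,s)$. In the \emph{third section} we recall the algebras involved and prove the two indefinite decompositions. In the \emph{fourth section} we state and prove the main theorem. An appendix relates our construction to the axioms of Lesieur and Enock and to the case of rank one.

\emph{Conventions}: We have $0\in\N$. The symbols $\odot$ and $\vt$ denote the algebraic and the von Neumann algebraic tensor product, and nsf means normal, semifinite and faithful. The formal adjoint of an operator $x$ on a pre-Hilbert space is $x^\dagger$. Following \cite{Pow71}, a $*$-representation $\theta$ on a dense invariant domain $\mcD$ is \emph{self-adjoint} if $\mcD=\bigcap_f\Dom(\theta(f)^*)$.

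\section{Multiplicity spaces and quantum groupoids}\label{Sec1}

\begin{Def}\label{DefQG}
Let $I$ be a finite set. A \emph{unimodular quantum groupoid over $I$} is a von Neumann algebra $P$ with the following data.
\begin{itemize}
\item Two mutually commuting families of non-zero projections $(\lambda_\e)_{\e\in I}$ and $(\rho_\e)_{\e\in I}$, each with sum $1$.
\item An injective, normal, coassociative $*$-homomorphism $\Gamma:P\to P\vt P$ with
\begin{equation}\label{EqUnits}
\Gamma(\lambda_\e\rho_\eta)=\sum_\kappa\lambda_\e\rho_\kappa\otimes\lambda_\kappa\rho_\eta.
\end{equation}
\item An nsf weight $\varphi$, with all $\lambda_\e,\rho_\e$ in its centralizer, such that for $x\geq0$ with $\varphi(x)<\infty$
\begin{equation}\label{EqInv}
(\id\otimes\varphi)\Gamma(x)=\sum_\e\varphi(\lambda_\e x\lambda_\e)\lambda_\e,\qquad
(\varphi\otimes\id)\Gamma(x)=\sum_\e\varphi(\rho_\e x\rho_\e)\rho_\e.
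\end{equation}
\end{itemize}
\end{Def}

For $|I|=1$ this is a unimodular locally compact quantum group \cite{KV03}. In general it is a measured quantum groupoid, see the appendix.

In this section and the next, $\mcO$ is the Hopf $*$-algebra of a compact matrix quantum group, $h$ is its Haar state and $M$ is its von Neumann algebra. By a \emph{representation} we mean a unital $*$-representation $\pi$ of $\mcO$ on a Hilbert space $L_\pi$. We call it \emph{normal} if it extends normally to $M$, and we put $\pi*\pi'=(\pi\otimes\pi')\Delta$. The unitary $x\otimes\zeta\mapsto x_{(1)}\otimes\pi(x_{(2)})\zeta$ on $L^2(M,h)\otimes L_\pi$ conjugates $x\otimes1$ into $(\id\otimes\pi)\Delta(x)$. By this and its mirror image, $\pi*\pi'$ is normal as soon as one of the factors is.

We fix a unital $*$-subalgebra $\msA\subseteq\mcO$ with $\Delta(\msA)\subseteq\msA\odot\mcO$, and we assume that its weak closure $A\subseteq M$ has the form
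\[
A\cong\bigoplus_{\e\in I}B(H_\e),\qquad I\textrm{ finite}.
\]
We let $A$ act on $H=\oplus_\e H_\e$, and we write $p_\e$ for the projection onto $H_\e$. We choose unit vectors $v_\e\in H_\e$, with rank one projections $e_\e$. For each representation $\pi$, the map $(\id\otimes\pi)\Delta$ gives a normal unital $*$-homomorphism
\[
\alpha_\pi:A\to A\vt B(L_\pi),\qquad (\alpha_\pi\otimes\id)\alpha_{\pi'}=\alpha_{\pi*\pi'}.
\]

\begin{Def}
The \emph{multiplicity spaces} of $\pi$ are
\[
F_\pi^{\e\eta}=(p_\e\otimes1)\alpha_\pi(e_\eta)(H\otimes L_\pi),\qquad F_\pi=\bigoplus_{\e,\eta}F_\pi^{\e\eta}.
\]
We let $\lambda_\e$, resp.~$\rho_\eta$, be the projection of $F_\pi$ onto the summands with first index $\e$, resp.~second index $\eta$.
\end{Def}

There is an isometry
\[
G_\pi:H\otimes L_\pi\to F_\pi\otimes H,\qquad \alpha_\pi(y)\xi\mapsto\xi\otimes yv_\eta\qquad(y\in A,\ \xi\in F_\pi^{\e\eta}),
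\]
and it satisfies
\begin{equation}\label{EqG}
G_\pi G_\pi^*=\sum_\eta\rho_\eta\otimes p_\eta,\qquad G_\pi\alpha_\pi(y)=(1\otimes y)G_\pi,\qquad G_\pi(p_\e\otimes1)=(\lambda_\e\otimes1)G_\pi.
\end{equation}
If $u:L_\pi\to L_{\pi'}$ is an intertwiner, then $1\otimes u$ restricts to a map $F_\pi\to F_{\pi'}$, and $G_\pi$ is natural for these maps.

\begin{Lem}\label{LemTens}
There are natural and associative unitary identifications $F^{\e\eta}_{\pi*\pi'}=\oplus_\kappa F_\pi^{\e\kappa}\otimes F_{\pi'}^{\kappa\eta}$ under which
\[
G_{\pi*\pi'}=(1\otimes G_{\pi'})(G_\pi\otimes1).
\]
\end{Lem}
\begin{proof}
By \eqref{EqG}, the right hand side maps $H_\e\otimes L_\pi\otimes L_{\pi'}$ isometrically onto $\oplus_{\kappa,\eta}F_\pi^{\e\kappa}\otimes F_{\pi'}^{\kappa\eta}\otimes H_\eta$, and it intertwines $\alpha_{\pi*\pi'}(y)$ with $1\otimes1\otimes y$. Taking $y=e_\eta$ gives the identification. For three representations, both bracketings come from the same product of three isometries.
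\end{proof}

Fix a faithful normal representation $\pi_0$ of $M$ on a space $L$. We drop the index $\pi_0$ from the notation.

\begin{Def}
We let $P\subseteq B(F)$ be the commutant of the restriction of $1\otimes M'$ to $F$.
\end{Def}

The $\lambda_\e$ and $\rho_\eta$ belong to $P$. Each $\lambda_\e\rho_\eta$ is non-zero, because $(\id\otimes h)\alpha(e_\eta)=h(e_\eta)1\neq0$.

A normal representation $\pi$ embeds in a multiple of $\pi_0$, and intertwiners between multiples of $\pi_0$ are matrices over $M'$. Hence $F_\pi$ carries a normal representation $\wt\pi$ of $P$ which is independent of the embedding and natural in $\pi$. In the same way one sees that
\begin{equation}\label{EqNat}
(\id\otimes\pi)\bigl(G^*(x\otimes y)G\bigr)=G_\pi^*(\wt\pi(x)\otimes y)G_\pi,\qquad x\in P,\ y\in B(H).
\end{equation}

\begin{Prop}\label{PropCop}
Let $\Gamma(x)$ be the action of $x\in P$ on $F_{\pi_0*\pi_0}\subseteq F\otimes F$, extended by zero. Then $\Gamma:P\to P\vt P$ is an injective, normal, coassociative $*$-homomorphism satisfying \eqref{EqUnits}.
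\end{Prop}
\begin{proof}
Elements of $M'\odot M'$ are self-intertwiners of $\pi_0*\pi_0$, so $\Gamma(x)\in P\vt P$ by naturality. Naturality also shows, for normal $\pi$ and $\pi'$, that $(\wt\pi\otimes\wt\pi')\Gamma(x)$ is the action of $x$ on $F_{\pi*\pi'}$ extended by zero. Hence both $(\Gamma\otimes\id)\Gamma(x)$ and $(\id\otimes\Gamma)\Gamma(x)$ are the action of $x$ on $F_{\pi_0*\pi_0*\pi_0}$ extended by zero. Injectivity holds because $\pi_0$ embeds in a multiple of $\pi_0*\pi_0$. Finally, \eqref{EqUnits} follows from Lemma \ref{LemTens}.
\end{proof}

\section{Invariant weights}\label{Sec2}

Let $\omega$ be the restriction of $h$ to $A$, and write $\omega=\Tr(D\,\cdot\,)$ with $D\in A$. In this section we assume that $h=\tau(Q\,\cdot\,)$ for an nsf trace $\tau$ and a positive $Q\in M$, and that
\begin{equation}\label{EqMod}
(D^{-it}\otimes Q^{it})\alpha(y)(D^{it}\otimes Q^{-it})=\alpha(D^{it}yD^{-it}),\qquad y\in A,\ t\in\mathbb{R}.
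\end{equation}

Choose an orthonormal basis of $H$ consisting of vectors $u_a\in H_{[a]}$, with $[a]\in I$, such that $Du_a=d_au_a$. Define $M'$-linear maps from $L$ to $F^{[a][b]}$ by
\[
G(u_a\otimes\zeta)=\sum_bG_{ab}\zeta\otimes u_b,\qquad \wh G_{ab}=(d_a/d_b)^{1/2}G_{ab}.
\]
By \eqref{EqG} we have
\begin{equation}\label{EqU1}
\sum_bG_{ab}^*G_{a'b}=\delta_{aa'},\qquad\sum_aG_{ab}G_{ab'}^*=\delta_{bb'}\rho_{[b]}.
\end{equation}
By \eqref{EqNat} and Lemma \ref{LemTens} we have, for $x\in P$,
\begin{equation}\label{EqDel}
\Delta(G_{ab}^*xG_{a'b'})=\sum_{c,c'}(G_{ac}\otimes G_{cb})^*\,\Gamma(x)\,(G_{a'c'}\otimes G_{c'b'}).
\end{equation}
After rescaling, \eqref{EqDel} also holds for $\wh G$.

\begin{Lem}
We have
\begin{equation}\label{EqU2}
\sum_a\wh G_{ab}^*\wh G_{ab'}=\delta_{bb'},\qquad\sum_b\wh G_{ab}\wh G_{a'b}^*=\delta_{aa'}\lambda_{[a]}.
\end{equation}
\end{Lem}
\begin{proof}
For $[b]=[b']$, let $e_{bb'}\in A$ be the matrix unit. The $(a,a')$-entry of $\alpha(e_{bb'})$ is $G_{ab}^*G_{a'b'}$, so the first identity expresses that $(\omega\otimes\id)\alpha(e_{bb'})=\omega(e_{bb'})$. For $[b]\neq[b']$ it is trivial. Hence $\wh G:\zeta\otimes\bar u_b\mapsto\sum_a\bar u_a\otimes\wh G_{ab}\zeta$ is an isometry from $L\otimes\bar H$ into $\oplus_\e\bar H_\e\otimes\lambda_\e F$. The second identity says that it is onto.

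Realize the GNS-space of $\omega$ as $\oplus_\e\bar H_\e\otimes H_\e$, with cyclic vector $\xi_\omega=\sum_ad_a^{1/2}\bar u_a\otimes u_a$. The antipode shows that $\Delta(\msA)(1\otimes\mcO)$ spans $\msA\odot\mcO$. So the vectors $\alpha(e_{b'b})(\xi_\omega\otimes\zeta)$ are total in $\oplus_\e\bar H_\e\otimes H_\e\otimes L$. The map $1\otimes G$ sends this space onto $\oplus_{\e,\eta}\bar H_\e\otimes F^{\e\eta}\otimes H_\eta$, and it sends these vectors to $d_b^{1/2}\wh G(\zeta\otimes\bar u_b)\otimes u_{b'}$. Thus $\wh G$ has dense range.
\end{proof}

By \eqref{EqMod}, the unitaries $\alpha(D^{-it})(D^{-it}\otimes Q^{it})$ form a one-parameter group which commutes with $\alpha(A)$, with the $p_\e\otimes1$ and with $1\otimes M'$. Its restriction to $F$ is therefore of the form $\wt Q^{it}$, where $\wt Q$ is positive, injective, affiliated with $P$, and commutes with all $\lambda_\e,\rho_\eta$. Let $\wt\tau$ be the nsf trace on $P$ such that $\wt\tau(ww^*)=\tau(w^*w)$ for all bounded $M'$-linear $w:L\to F$.

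\begin{Def}
We let $\varphi$ be the nsf weight $\wt\tau(\wt Q\,\cdot\,)$ on $P$.
\end{Def}

\begin{Lem}
For positive $x\in P$ we have
\begin{equation}\label{EqW}
\sum_ad_a^{-1}h(G_{ab}^*xG_{ab})=d_b\,\varphi(\rho_{[b]}x\rho_{[b]}),\qquad
\sum_bd_b^{-1}h(\wh G_{ab}^*x\wh G_{ab})=d_a\,\varphi(\lambda_{[a]}x\lambda_{[a]}).
\end{equation}
\end{Lem}
\begin{proof}
By construction $G(D^{-it}\otimes Q^{it})=(\wt Q^{it}\otimes D^{it})G$, that is, $G_{ab}Q^{it}=(d_ad_b\wt Q)^{it}G_{ab}$. Hence $G_{ab}G_{ab}^*$ commutes with $\wt Q$, and
\[
h(G_{ab}^*xG_{ab})=\wt\tau(x^{1/2}G_{ab}QG_{ab}^*x^{1/2})=d_ad_b\,\wt\tau(x^{1/2}\,\wt QG_{ab}G_{ab}^*\,x^{1/2}).
\]
The same holds for $\wh G$. Now sum, using normality and the second identities in \eqref{EqU1} and \eqref{EqU2}.
\end{proof}

\begin{Theorem}\label{TheoGen}
Under the above assumptions, $(P,\Gamma,\varphi)$ is a unimodular quantum groupoid over $I$.
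\end{Theorem}
\begin{proof}
Only \eqref{EqInv} remains to be shown. Let $x\geq0$ with $\varphi(x)<\infty$, and fix $b$. By \eqref{EqU1} the row $(G_{ab})_a$ is a contraction, so
\[
w_{aa'}=h(G_{ab}^*xG_{a'b}),\qquad y_{cc'}=(\id\otimes h)\bigl((1\otimes G_{cb}^*)\Gamma(x)(1\otimes G_{c'b})\bigr)
\]
are the entries of bounded positive operators $w$ on $H$ and $y$ on $F\otimes H$. Applying $\id\otimes h$ to \eqref{EqDel} gives $w\otimes1=G^*yG$. By \eqref{EqUnits} we have $y_{cc'}=\rho_{[c]}y_{cc'}\rho_{[c']}$, so $y$ is supported on the range of $G$. Hence $y=G(w\otimes1)G^*$.

By \eqref{EqW}, the positive matrix $w'_{aa'}=(d_ad_{a'})^{-1/2}w_{aa'}$ has finite trace, so it defines a normal functional. Slicing the second identity of \eqref{EqU2} with this functional gives
\[
\sum_cd_c^{-1}y_{cc}=\sum_c\sum_{a,a'}w'_{aa'}\wh G_{ac}\wh G_{a'c}^*=\sum_ad_a^{-1}w_{aa}\lambda_{[a]}.
\]
Put $\rho=\rho_{[b]}$. Evaluating both ends by \eqref{EqW} and dividing by $d_b$, we obtain
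\[
(\id\otimes\varphi)\bigl((1\otimes\rho)\Gamma(x)(1\otimes\rho)\bigr)=\sum_\e\varphi(\rho\lambda_\e x\lambda_\e\rho)\lambda_\e.
\]
The sum over $[b]\in I$ is the first identity in \eqref{EqInv}.

Now replace $G_{ab}$ by $\wh G_{ba}$ and $\wh G_{ab}$ by $G_{ba}$, interchange $\lambda$ and $\rho$, and flip the legs of $\Delta$ and $\Gamma$. This preserves the collection of relations \eqref{EqUnits} and \eqref{EqU1}--\eqref{EqW}. As $h$ is invariant on both sides, the same argument proves the second identity.
\end{proof}

\section{The $*$-algebras $\mcO_q(SU(\e,\eta))$, $\mcO_q(T(N))$ and $\mcO_q(H(N))$}

From now on $0<q<1$ and $N=r+s$. Changing the sign of the form if necessary, we assume $r\geq s\geq1$. We let $I$ be the set of all $\e\in\{\pm1\}^N$ with $r$ positive entries, and we view its elements as diagonal matrices.

\subsection{Definition of $\mcO_q(SU(\e,\eta))$}

We use the conventions of \cite{DCF}. Put
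\[
R=q^{-1}\sum_ie_{ii}\otimes e_{ii}+\sum_{i\neq j}e_{ii}\otimes e_{jj}+(q^{-1}-q)\sum_{i<j}e_{ij}\otimes e_{ji}.
\]
An $N$-by-$N$ matrix $X$ over an algebra is a \emph{quantum matrix} if $RX_{(1)}X_{(2)}=X_{(2)}X_{(1)}R$, where the subscripts indicate the two matrix legs. We write $\Lambda^kX$ for the matrix of its quantum $k$-minors, indexed by the $k$-element subsets of $\{1,\ldots,N\}$, so that $\Lambda^NX=\Det_q(X)$. If the entries of two quantum matrices $X$ and $Y$ commute with each other, then $XY$ is a quantum matrix and $\Lambda^k(XY)=\Lambda^kX\,\Lambda^kY$. We write $a_k(X)$ for the minor on the last $k$ rows and the first $k$ columns.

The Hopf algebra $\mcO_q(SL(N))$ is generated by a universal quantum matrix $g$ with $\Det_q(g)=1$. The involution $g^*=g^{-1}$ turns it into $\mcO=\mcO_q(SU(N))$, and in that case we call the generating matrix $U$. Composing this involution with the automorphism $g\mapsto\e g\eta$ gives the following algebras.

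\begin{Def}
For $\e,\eta\in I$, we let $\mcO_q(SU(\e,\eta))$ be $\mcO_q(SL(N))$ with the involution $g^*=\eta g^{-1}\e$.
\end{Def}

For each $\kappa\in I$, the coproduct is a $*$-homomorphism from $\mcO_q(SU(\e,\eta))$ to $\mcO_q(SU(\e,\kappa))\odot\mcO_q(SU(\kappa,\eta))$. The $\mcO_q(SU(\e,\e))$ are the FRT Hopf $*$-algebras of $SU(r,s)$.

\subsection{Reflection equation algebra and Harish-Chandra map}\label{SecRE}

We collect some known facts. Apart from \eqref{EqNewton}, they can be found in \cite[Sections 3.1 and 3.3]{DCF}.

The $*$-algebra $\mcO_q(H(N))$ is generated by a self-adjoint matrix $Z$ satisfying the reflection equation $R_{21}Z_{(1)}RZ_{(2)}=Z_{(2)}R_{21}Z_{(1)}R$. Its principal $k$-by-$k$ block generates $\mcO_q(H(k))$. The Hopf algebra $\mcO_q(T(N))$ is generated by an upper triangular quantum matrix $T^+$ and a lower triangular one $T^-$, with commuting diagonal entries $T^\pm_{kk}=T_k^{\pm1}$. It has a PBW-decomposition into off-diagonal entries of $T^+$, diagonal entries, and off-diagonal entries of $T^-$, in this order.

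The quantum Cholesky map $Z\mapsto(T^-)^{-1}T^+$ embeds $\mcO_q(H(N))$ in $\mcO_q(T(N))$. The self-adjoint elements $B_k=T_1^2\cdots T_k^2$ belong to $\mcO_q(H(N))$, and $B_k$ is central in $\mcO_q(H(k))$. One recovers $\mcO_q(T(N))$ by adjoining to $\mcO_q(H(N))$ commuting invertible square roots $T_1\cdots T_k$ of the $B_k$, subject to
\begin{equation}\label{EqQC}
T_kZ_{ij}=q^{\delta_{ki}-\delta_{kj}}Z_{ij}T_k.
\end{equation}
The relation \eqref{EqQC} also holds with $T^\pm_{ij}$ in place of $Z_{ij}$. We put $B=B_1\cdots B_{N-1}$. The antipode of $\mcO_q(T(N))$ satisfies $S^2(x)=B^{-1}xB$.

Quantum $U(N)$ acts on $\mcO_q(H(N))$ by the coaction $Z\mapsto U^*ZU$. The corresponding infinitesimal action of $x\in\mcO_q(T(N))$ is, in Sweedler notation, $x\rhd a=x_{(2)}aS^{-1}(x_{(1)})$. With $R^+=R$ and $R^-=R_{21}^{-1}$, one has
\begin{equation}\label{EqAd}
(T^\pm_{(1)})^{-1}Z_{(2)}T^\pm_{(1)}=R^\pm Z_{(2)}(R^\pm)^{-1}.
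\end{equation}

Averaging over quantum $U(N)$, or equivalently over quantum $SU(N)$, gives a projection $E$ of $\mcO_q(H(N))$ onto its center. Put $x_k=q^{2k-2}T_k^2$. On a vector killed by all $T^-_{ij}$ with $i>j$, a central element $z$ acts as a Laurent polynomial $\chi(z)$ in the $x_k$. The Harish-Chandra homomorphism $\chi$ is injective, since finite-dimensional modules separate the elements. For $n\in\N^N$ and $\mu_i=n_i+\cdots+n_N$, the computation in \cite[Section 3.3]{DCF} reads
\begin{equation}\label{EqHC}
\chi\bigl(E(B_1^{n_1}\cdots B_N^{n_N})\bigr)=\frac{s_\mu(x_1,\ldots,x_N)}{s_\mu(1,q^2,\ldots,q^{2N-2})},
\end{equation}
where $s_\mu$ is the Schur polynomial. Finally, the quantum traces $\Tr_q(Z^m)=\sum_iq^{2(N-i)}(Z^m)_{ii}$ are central, and the quantum Newton identities \cite{GZB91,PS95} state that
\begin{equation}\label{EqNewton}
1+(1-q^2)\sum_{m\geq1}\chi(\Tr_q(Z^m))u^m=\prod_{k=1}^N\frac{1-q^2x_ku}{1-x_ku}.
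\end{equation}

\subsection{Indefinite quantum Cholesky decomposition}

Let $K$ be the permutation matrix which interchanges $i$ and $N+1-i$ for $i\leq s$ and fixes the other indices. It solves the reflection equation \cite{NDS97,Mud02}. Hence $Z\mapsto U^*KU$ defines an equivariant $*$-homomorphism $\mcO_q(H(N))\to\mcO$. We take $\msA$ to be its image, and we keep the names $Z$ and $B_k$ for the images of these elements. Note that now $Z^2=1$. As before, $A$ is the weak closure of $\msA$ and $\omega=h|_A$.

For $\e\in I$, put
\[
x_k^\e=\e_k\,q^{2\,\#\{i<k\,\mid\,\e_i=\e_k\}},\qquad b_k^\e=q^{-k(k-1)}x_1^\e\cdots x_k^\e.
\]

\begin{Lem}\label{LemSpec}
The joint distribution of $B_1,\ldots,B_N$ in the state $\omega$ is purely atomic. Each atom has the form $(q^{2m_k}b^\e_k)_k$ with $\e\in I$, $m_k\in\N$ and $m_N=0$. There is $C>0$ such that, for every $\e\in I$, the point $b^\e$ has mass $C|b_1^\e\cdots b_{N-1}^\e|$.
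\end{Lem}
\begin{proof}
In $\msA$, the element $(1-q^2)\Tr_q(Z^m)$ equals $1-q^{2N}$ for even $m$ and $q^{2s}-q^{2r}$ for odd $m$. With these values the left hand side of \eqref{EqNewton} is $(1-q^{2r}u)(1+q^{2s}u)/(1-u^2)$. This is the value of the right hand side at
\[
x=(1,q^2,\ldots,q^{2r-2},-1,-q^2,\ldots,-q^{2s-2}).
\]
Taking logarithms in \eqref{EqNewton} shows that the $\chi(\Tr_q(Z^m))$ generate all symmetric polynomials. Hence $\omega(B_1^{n_1}\cdots B_N^{n_N})$ is the value of \eqref{EqHC} at $x$.

Put $l_i=\mu_i+N-i$. The $x_i$ are distinct. So, up to constants independent of $n$, the numerator in \eqref{EqHC} is $\det(x_j^{l_i})$ and the denominator is $\prod_iq^{2(i-1)l_i}\prod_{i<j}(1-q^{2(l_i-l_j)})$. Expanding in geometric series gives
\[
\omega(B_1^{n_1}\cdots B_N^{n_N})=C'\sum_{w\in S_N}\sum_\beta\mathrm{sgn}(w)\,\mathcal{P}(\beta)\prod_{k<N}b_k(w,\beta)\prod_{k\leq N}b_k(w,\beta)^{n_k}.
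\]
Here $C'\neq0$, the vector $\beta\in\mathbb{Z}^N$ runs over the sums of positive roots, $\mathcal P$ is Kostant's partition function, and
\[
b_k(w,\beta)=q^{-k(k-1)+2(\beta_1+\cdots+\beta_k)}x_{w(1)}\cdots x_{w(k)}.
\]
The series converges absolutely, also for $n=0$, and the points $b(w,\beta)$ form a bounded set. A compactly supported signed measure is determined by its moments, so the series displays the joint distribution.

Fix the signs $\e_k$ of the $x_{w(k)}$. Then $b_k(w,\beta)\in q^{2\N}b_k^\e$, and $b_N(w,\beta)=b_N^\e$. Moreover $b(w,\beta)=b^\e$ precisely when $\beta=0$ and $x_{w(k)}=x_k^\e$ for all $k$. The lemma follows with $C=|C'|$.
\end{proof}

\begin{Prop}\label{PropChol}
We have $A\cong\oplus_{\e\in I}B(H_\e)$, with the following properties.
\begin{enumerate}
\item The $B_k$ are jointly diagonalizable on $H_\e$, with eigenvalues in $q^{2\N}b_k^\e$. The joint eigenvalue $b^\e$ is simple. If $v_\e$ is a unit eigenvector for it, then the span $H_\e^0$ of all joint eigenvectors equals $\msA v_\e$.
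\item The action on $H_\e^0$ extends to $\mcO_q(T(N))$, in such a way that $Z=(T^+)^\dagger\e T^+$ and $\Det_q(T^+)$ is a non-zero scalar independent of $\e$.
\end{enumerate}
\end{Prop}
\begin{proof}
Represent $A$ faithfully and normally. As $\omega$ is faithful, Lemma \ref{LemSpec} shows that the joint eigenvectors of the $B_k$ are total. Let $V_\e$ be the span of those whose eigenvalues have the same signs as $b^\e$. It is non-zero, and it is $\msA$-invariant by \eqref{EqQC}. On $V_\e$ put
\[
T_k=\sqrt{\e_k}\,|B_kB_{k-1}^{-1}|^{1/2},
\]
where $B_0=1$, $\sqrt1=1$ and $\sqrt{-1}$ is fixed once and for all. These operators satisfy \eqref{EqQC}, so the action extends to $\mcO_q(T(N))$. We have $\Det_q(T^+)=\sqrt{-1}^{\,s}|b_N^\e|^{1/2}$, which does not depend on $\e$.

Now $(T^-)^{-1}T^+$ and its formal adjoint are two factorizations of $Z$ into an invertible lower and an invertible upper triangular matrix. Hence $T^-(T^+)^\dagger$ is diagonal. Its entries are $T_k^{-1}T_k^\dagger=\e_k$, and so $Z=(T^+)^\dagger\e T^+$.

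Call a joint eigenvector \emph{highest} if it is killed by all $T^-_{ij}$ with $i>j$. Let $\xi\in V_\e$ be highest, and let $x_k$ now denote the eigenvalue of $q^{2k-2}T_k^2$ on $\xi$. Since $Z=Z^{-1}=(T^+)^{-1}T^-$, we have $Z_{kk}\xi=T_k^{-2}\xi$. On the other hand, the linear term of \eqref{EqNewton} for the principal $k$-by-$k$ block gives $\sum_{i\leq k}q^{2(k-i)}Z_{ii}\xi=(x_1+\cdots+x_k)\xi$. Comparing the cases $k$ and $k-1$, we get
\[
x_k^2+(1-q^2)(x_1+\cdots+x_{k-1})x_k-q^{2k-2}=0.
\]
Suppose that $x_i=x_i^\e$ for $i<k$, and that $m$ of these numbers are positive and $n$ are negative. Then the equation reads $(x_k-q^{2m})(x_k+q^{2n})=0$, so $x_k=x_k^\e$. By induction, $\xi$ has eigenvalue $b^\e$.

By the PBW-decomposition, $\msA\xi=\mcO_q(T(N))\xi$ has finite-dimensional eigenspaces, and the eigenspace for $b^\e$ is $\C\xi$. For the same reason, the vector state of $\xi/\|\xi\|$ depends only on $\e$. So the closure of $\msA\xi$ is an irreducible representation $H_\e$ depending only on $\e$. Different $\e$ give inequivalent representations.

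Finally, each $T^-_{ij}$ with $i>j$ multiplies the eigenvalues of $|B|$ by at least $q^{-2}$. As $B$ is bounded, every non-zero closed invariant subspace contains a highest vector. Hence our representation is a direct sum of copies of the $H_\e$, and all of them occur.
\end{proof}

We are thus in the situation of Section \ref{Sec1}, where we use the vectors $v_\e$ just found. Put $H^0=\oplus_\e H_\e^0$ and
\[
\msK=\sum_\e\msA e_\e\msA.
\]
This is the span of the rank one operators formed from two vectors in the same $H_\e^0$. It is weakly dense in $A$, and it is a bimodule over $\mcO_q(T(N))$.

Every $x\in\mcO_q(T(N))$ acts as a finite sum of products of an element of $\msA$ and a Laurent monomial in the $T_k$. As the $B_k$ are bounded and $B_N$ is scalar, $xB^m$ and $B^mx$ are bounded for large $m$.

\begin{Lem}\label{LemApp}
Given $f\in\msK$ and a finite subset of $\mcO_q(T(N))$, there are $f_n\in\msA$ such that $xf_nx'$ is bounded and converges in norm to $xfx'$, for all $x,x'$ in this subset.
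\end{Lem}
\begin{proof}
We may take $f=ae_\e a'$. The point $b^\e$ is isolated in the joint spectrum of the $B_k$, so $e_\e$ is a norm limit of polynomials $y_n$ in the $B_k$. Take for $f_n$ a fixed scalar multiple of $aB^my_nB^ma'$, with $m$ large.
\end{proof}

\begin{Prop}\label{PropDens}
The density of $\omega$ is $D=C|B|$.
\end{Prop}
\begin{proof}
We have $\omega(x\rhd f)=\varepsilon(x)\omega(f)$ for $f\in\msA$, and so for $f\in\msK$ by Lemma \ref{LemApp}. Since $xf=x_{(2)}\rhd(fS^{-2}(x_{(1)}))$, it follows that $\omega(xf)=\omega(fBxB^{-1})$. Hence the functional $\omega'(f)=\omega(B^{-1}f)$ on $\msK$ satisfies $\omega'(xf)=\omega'(fx)$. Taking $x=B_k$, we see that $\omega'$ kills the rank one operators formed from eigenvectors with different eigenvalues. Therefore
\[
\omega'(ae_\e a')=\omega'(a'ae_\e)=\omega'(e_\e a'ae_\e)=\omega'(e_\e)\Tr(ae_\e a').
\]
So $D$ is a multiple of $B$ on each $H_\e$. The constants are given by Lemma \ref{LemSpec}.
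\end{proof}

\subsection{Indefinite quantum $QR$-decomposition}

Let $\pi$ be any representation of $\mcO$. In this subsection we omit the index $\pi$ where possible, and we write $U$ for $\pi(U)$. Put
\[
\mcS=\bigcap_m\Dom(|B|^{-m}\otimes1)\subseteq H\otimes L_\pi.
\]
Each $x\in\mcO_q(T(N))$ is a finite sum of elements which commute with $|B|$ up to a scalar and which are bounded relative to a power of $|B|^{-1}$. Hence $x\otimes1$ and its formal adjoint extend to operators on $\mcS$, continuous for the norms $\|(|B|^{-m}\otimes1)\,\cdot\,\|$. So on $\mcS$ we have the invertible quantum matrices
\[
X^\pm=T^\pm U.
\]
Note that a subspace lies in $\mcS$ as soon as the closures of the $T_k^{\pm1}\otimes1$ are defined on it and preserve it.

\begin{Lem}\label{LemSmooth}
For $f\in\msK$ we have $\alpha(f)\mcS\subseteq\mcS$, and on $\mcS$
\begin{equation}\label{EqComm}
\alpha(f)X^\pm=X^\pm\alpha\bigl((T^\pm)^{-1}fT^\pm\bigr).
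\end{equation}
\end{Lem}
\begin{proof}
We first claim that for $f\in\msA$
\begin{equation}\label{EqComm2}
(T^\pm)^{-1}\alpha(f)T^\pm=U\alpha\bigl((T^\pm)^{-1}fT^\pm\bigr)U^{-1}.
\end{equation}
Both sides are multiplicative in $f$, so we only need to consider the entries of $Z$. By \eqref{EqAd}, the claim then becomes
\[
U_{(2)}^{-1}R^\pm Z_{(2)}(R^\pm)^{-1}U_{(2)}=U_{(1)}R^\pm U_{(2)}^{-1}Z_{(2)}U_{(2)}(R^\pm)^{-1}U_{(1)}^{-1}.
\]
This holds since $U_{(1)}R^\pm U_{(2)}^{-1}=U_{(2)}^{-1}R^\pm U_{(1)}$ and $U_{(1)}$ commutes with $Z_{(2)}$.

Let $\msF$ be the span of the operators $(1\otimes u)\alpha(f)(1\otimes u')$ with $f\in\msK$ and $u,u'\in\pi(\mcO)$. Fix $f\in\msK$, and approximate it by $f_n\in\msA$ as in Lemma \ref{LemApp}. Then the right hand side of \eqref{EqComm2} for $f_n$ converges in norm to a matrix $Y^\pm$ over $\msF$. The $k$-th diagonal entry of the left hand side is $T_k^{\mp1}\alpha(f_n)T_k^{\pm1}$. Hence, for $\zeta\in\mcS$, the closure of $T_k^{\mp1}$ is defined on $\alpha(f)\zeta$ and sends it to $Y^\pm_{kk}T_k^{\mp1}\zeta$. So these closures preserve the span of $\msF\mcS$, which therefore lies in $\mcS$. We can now pass to the limit in all entries of \eqref{EqComm2}, viewed as sesquilinear forms on $\mcS$. This gives \eqref{EqComm}.
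\end{proof}

\begin{Def}
We put $\mcD_\pi^{\e\eta}=F_\pi^{\e\eta}\cap\mcS$ and $\mcD_\pi=\oplus_{\e,\eta}\mcD_\pi^{\e\eta}$. We let $\mcS^0$ be the span of $\alpha(\msK)\mcS$.
\end{Def}

By Lemma \ref{LemSmooth}, the space $\mcD_\pi^{\e\eta}$ is dense in $F_\pi^{\e\eta}$, and $\mcS^0\subseteq\mcS$ is dense in $H\otimes L_\pi$. Moreover
\[
G_\pi\mcS^0=\bigoplus_{\e,\eta}\mcD_\pi^{\e\eta}\odot H_\eta^0.
\]
The last tensor factor gives a second action of $\mcO_q(T(N))$, now on $\mcS^0$. We denote its generating matrices by $T'^\pm$.

\begin{Prop}\label{PropQR}
There is a $*$-representation $\theta_\pi$ of $\mcO_q(SU(\e,\eta))$ on each $\mcD_\pi^{\e\eta}$, natural in $\pi$, such that $g_\pi=\theta_\pi(g)$ satisfies
\begin{equation}\label{EqQR}
T^\pm U=g_\pi T'^\pm\qquad\textrm{on }\mcS^0\cong\bigoplus_{\e,\eta}\mcD_\pi^{\e\eta}\odot H^0_\eta.
\end{equation}
\end{Prop}
\begin{proof}
By \eqref{EqComm}, the entries of $(X^\pm)^{-1}$ preserve $\mcS^0$. Given $f\in\msK$, choose a projection $f_1\in\msK$ with $f_1T^\pm f=T^\pm f$. Multiplying \eqref{EqComm} for $f_1$ on the right by $\alpha(f)$ gives
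\begin{equation}\label{EqProp}
\alpha(f_1)X^\pm\alpha(f)=X^\pm\alpha(f).
\end{equation}
So the entries of $X^\pm$ preserve $\mcS^0$ as well. Since $(X^-)^{-1}X^+=U^{-1}ZU=\alpha(Z)=(T'^-)^{-1}T'^+$, we can define an invertible matrix of operators on $\mcS^0$ by
\[
g_\pi=X^+(T'^+)^{-1}=X^-(T'^-)^{-1}.
\]
Its entries commute with the $p_\e\otimes1$, and by \eqref{EqComm} with $\alpha(\msK)$. Hence they act only on the factors $\mcD_\pi^{\e\eta}$, and they commute with the entries of $T'^\pm$.

Write $X=X^+$, $T'=T'^+$ and $g=g_\pi$. As $X$ and $T'$ are quantum matrices,
\[
Rg_{(1)}g_{(2)}T'_{(1)}T'_{(2)}=RX_{(1)}X_{(2)}=X_{(2)}X_{(1)}R=g_{(2)}g_{(1)}RT'_{(1)}T'_{(2)}.
\]
So $g$ is a quantum matrix. From $\Det_q(T^+)=\Det_q(X)=\Det_q(g)\Det_q(T')$ and Proposition \ref{PropChol} we get $\Det_q(g)=1$. Finally, for $\xi,\xi'$ in $\C^N\otimes(\mcD^{\e\eta}_\pi\odot H_\eta^0)$, Proposition \ref{PropChol} gives
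\[
\langle X\xi,\e X\xi'\rangle=\langle\xi,\alpha(Z)\xi'\rangle=\langle T'\xi,\eta T'\xi'\rangle.
\]
As $T'$ and $g$ are invertible, this means that $g^\dagger=\eta g^{-1}\e$. Naturality is clear from the construction.
\end{proof}

The next lemma gives a test for membership of these domains.

\begin{Lem}\label{LemCrit}
Let $\mcE\subseteq H\otimes L_\pi$ be a subspace. Suppose that for each entry $x$ of $X^\pm$, taken with domain $\mcS$, the operator $(x^\dagger)^*$ is defined on $\mcE$ and preserves it. Then $\mcE\subseteq\mcS$.
\end{Lem}
\begin{proof}
On $\mcS$ we have $T_k^{\pm1}\otimes1=\sum_j(1\otimes\pi(S^{-1}(U_{jk})))X^\pm_{kj}$. The operator $y=T_k^{\pm1}\otimes1$ is diagonal, so $(y^\dagger)^*$ is its closure. This closure is therefore defined on $\mcE$ and maps it into the span of $(1\otimes\pi(\mcO))\mcE$. As it commutes with $1\otimes\pi(\mcO)$, it preserves this span.
\end{proof}

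\begin{Prop}\label{PropSA}
The $*$-representations $\theta_\pi$ are self-adjoint.
\end{Prop}
\begin{proof}
Fix $\e,\eta$, and let $\mcD^*=\bigcap_f\Dom(\theta_\pi(f)^*)\subseteq F_\pi^{\e\eta}$. The operators $\theta_\pi(f^*)^*$ preserve $\mcD^*$, and they extend $\theta_\pi$ to it. Put $\mcE=G_\pi^*(\mcD^*\odot H_\eta^0)$.

Let $\xi\in\mcE$ and let $x$ be an entry of $X^\pm$. Let $\xi'\in\mcE$ be the image of $\xi$ under the same entry of the extended matrix $g_\pi T'^\pm$. By \eqref{EqQR},
\[
\langle x^\dagger\zeta,\xi\rangle=\langle\zeta,\xi'\rangle,\qquad\zeta\in\mcS^0.
\]
Choose projections $f\leq f_1$ in $\msK$ such that $\alpha(f)$ fixes $\xi$ and $\xi'$ and such that \eqref{EqProp} holds. For $\zeta\in\mcS$, neither side of the last display changes when $\zeta$ is replaced by $\alpha(f_1)\zeta\in\mcS^0$. So the identity holds for all $\zeta\in\mcS$. By Lemma \ref{LemCrit} we get $\mcD^*\subseteq\mcE\subseteq\mcS$, that is, $\mcD^*=\mcD_\pi^{\e\eta}$.
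\end{proof}

\begin{Prop}\label{PropTens}
Under the identification of Lemma \ref{LemTens} we have $\mcD_\pi^{\e\kappa}\odot\mcD_{\pi'}^{\kappa\eta}\subseteq\mcD_{\pi*\pi'}^{\e\eta}$. On this subspace $\theta_{\pi*\pi'}=(\theta_\pi\otimes\theta_{\pi'})\Delta$.
\end{Prop}
\begin{proof}
Use $G_\pi\otimes1$ to view $F_\pi^{\e\kappa}\otimes H_\kappa\otimes L_{\pi'}$ as a subspace of $H\otimes L_\pi\otimes L_{\pi'}$. The space $\mcD_\pi^{\e\kappa}\odot H_\kappa^0\odot L_{\pi'}$ then lies in $\mcS_{\pi*\pi'}$, and on it \eqref{EqQR} gives
\begin{equation}\label{EqXX}
X^\pm_{\pi*\pi'}=X^\pm_\pi\,\pi'(U)=g_\pi X^\pm_{\pi'}.
\end{equation}
Put $\mcE=\mcD_\pi^{\e\kappa}\odot(p_\kappa\otimes1)\mcS_{\pi'}$. The space $H^0\odot L_{\pi'}$ is dense in $\mcS_{\pi'}$ for its defining norms, and $X^\pm_{\pi'}$ is continuous for these. Hence the closures of the entries of $X^\pm_{\pi*\pi'}$ are defined on $\mcE$ and satisfy \eqref{EqXX} there. In particular they preserve $\mcE$, so $\mcE\subseteq\mcS_{\pi*\pi'}$ by Lemma \ref{LemCrit}. This proves the inclusion of domains. On $\mcD_\pi^{\e\kappa}\odot\mcD_{\pi'}^{\kappa\eta}\odot H_\eta^0$, the identity \eqref{EqXX} reads $g_{\pi*\pi'}T'^\pm=g_\pi g_{\pi'}T'^\pm$, which proves the second statement.
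\end{proof}

\section{The measured quantum groupoid of quantum $SU(r,s)$}

\subsection{Statement of the main theorem}

Let $\T$ be the diagonal torus of $SU(N)$. Write $\underline k=\{1,\ldots,k\}$ and $a_k=a_k(g)$. For $k,m\geq1$ with $k+m\leq N$, put
\[
f_{km}=\sum_{J\subseteq\{m+1,\ldots,N\},\ |J|=k}\bigl((\Lambda^kg)^{-1}\bigr)_{\underline k,J}\,(\Lambda^kg)_{J,\underline k}\in\mcO_q(SL(N)).
\]

\begin{Theorem}\label{TheoMain}
Let $r,s\geq1$ and $0<q<1$. There exist a unimodular quantum groupoid $(P,\Gamma,\varphi)$ over $I$, acting on a Hilbert space $F$, and dense subspaces $\mcD^{\e\eta}\subseteq\lambda_\e\rho_\eta F$, with the following properties.
\begin{enumerate}
\item Each $\mcD^{\e\eta}$ carries a faithful self-adjoint $*$-representation $\theta$ of $\mcO_q(SU(\e,\eta))$. For $f\in\mcO_q(SL(N))$, the closure $\mathbf f$ of $\theta(f)$ on $\oplus_{\e,\eta}\mcD^{\e\eta}$ is affiliated with $P$.
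\item The operator $\Gamma(\mathbf f)$ extends $(\theta\otimes\theta)\Delta(f)$ on each $\mcD^{\e\kappa}\odot\mcD^{\kappa\eta}$.
\item We have $F=F_0\otimes L^2(\T)$ and $P=B(F_0)\vt L^\infty(\T)$. The operators $\mathbf f_{km}$ and $\mathbf a_k$ are normal, and together with the $\lambda_\e$ they generate a maximal abelian subalgebra of $P$.
\item Up to a scalar, $\varphi$ has density $|\mathbf a_1|^2\cdots|\mathbf a_{N-1}|^2$ with respect to $\Tr\otimes\int_\T$.
\end{enumerate}
\end{Theorem}

Property (3) shows that the coordinate functions act without superfluous multiplicity. We first compute the multiplicity spaces of the elementary representations of $\mcO$, and then assemble them.

\subsection{The elementary representations}

Define $a,c\in B(\ell^2(\N))$ by $a\delta_n=(1-q^{2n})^{1/2}\delta_{n-1}$ and $c\delta_n=q^n\delta_n$. For $1\leq i<N$, let $\pi_i$ be the representation which sends $U$ to the identity matrix modified by the block
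\[
\begin{pmatrix}a&-qc\\c&a^*\end{pmatrix}
\]
in the rows and columns $i,i+1$. We call a representation \emph{diagonal} if it sends $U$ to a diagonal matrix. Examples are the characters $\pi_z$ for $z\in\T$, and their direct integral $\pi_\T$ on $L^2(\T)$.

\begin{Lem}\label{LemDiag}
If $\pi$ is diagonal, then $F_\pi^{\e\eta}=0$ for $\e\neq\eta$, and $\mcD_\pi^{\e\e}=F_\pi^{\e\e}=v_\e\otimes L_\pi$ with $g_\pi=\pi(U)$.
\end{Lem}
\begin{proof}
We have $\alpha_\pi(B_k)=B_k\otimes1$ for all $k$. This determines the spaces and gives $T_k'=T_k$. By \eqref{EqQR}, the matrix $g_\pi$ is both upper and lower triangular, with the same diagonal as $\pi(U)$.
\end{proof}

\begin{Lem}\label{LemElem}
Let $\pi=\pi_i$. The matrix $g_\pi$ agrees with the identity outside the block $i,i+1$. If $F_\pi^{\e\eta}\neq0$, then $\e_k=\eta_k$ for $k\neq i,i+1$. Moreover, $F_\pi^{\e\eta}$ has an orthonormal basis in $\mcD_\pi^{\e\eta}$ consisting of eigenvectors of $\gamma=(g_\pi)_{i+1,i}$, and the eigenvalues have distinct non-zero absolute values.
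\end{Lem}
\begin{proof}
We have $\alpha_\pi(B_k)=B_k\otimes1$ for $k\neq i$. For $k<i$ this is because the principal $k$-by-$k$ block of $Z$ is fixed. For $k>i$ it is because $B_k$ is coinvariant in $\mcO_q(H(k))$. Hence $\e_k=\eta_k$ and $T_k'=T_k$ for $k\neq i,i+1$. By \eqref{EqQR}, the matrix $g_\pi$ is block upper and block lower triangular, with entries $1$ on the diagonal outside the block.

On $\mcD_\pi^{\e\eta}$, the operator $T_i'$ is a non-zero scalar $t$, and the off-diagonal entries of $T'^-$ vanish. So the $(i+1,i)$-entries of \eqref{EqQR} give, for $\xi\in\mcD_\pi^{\e\eta}$,
\begin{equation}\label{EqRec}
t\gamma\xi=(T_{i+1}\otimes c)\xi,\qquad t^{-1}\gamma\xi=(T^-_{i+1,i}\otimes a+T_{i+1}^{-1}\otimes c)\xi.
\end{equation}
Thus $\gamma$ is a non-zero multiple of the restriction of the injective diagonal operator $W=|T_{i+1}|\otimes c$. By \eqref{EqQC} and the relation $ac=qca$, conjugation by $W$ multiplies $\alpha_\pi(Z_{jl})$ by $q^{\delta_{ij}-\delta_{il}}$. So the spectral projections of $W$ commute with all $\alpha_\pi(B_k)$, and hence with $\alpha_\pi(e_\eta)$. They also commute with $|B|\otimes1$ and $p_\e\otimes1$, so they preserve $\mcD_\pi^{\e\eta}$. It remains to show that each eigenspace of $W$ meets $\mcD_\pi^{\e\eta}$ in dimension at most one.

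We have $b_k^\e=b_k^\eta$ for $k\neq i$. So on $F_\pi^{\e\eta}$ the operator $B_k\otimes1$ equals $b_k^\e$ for $k\neq i$. By the PBW-decomposition, $F_\pi^{\e\eta}$ lies in the closed span of the $w_m\otimes\delta_n$, where $w_m$ runs over the non-zero vectors $(T^+_{i,i+1})^mv_\e$. The eigenvalue of $W$ on $w_m\otimes\delta_n$ is a fixed multiple of $q^{n-m}$. For $m\geq1$ the vector $w_m$ is not highest, so $T^-_{i+1,i}w_m$ is a non-zero multiple of $w_{m-1}$. Eliminating $\gamma$ from \eqref{EqRec}, we find that for $m,n\geq1$ the coefficient of $\xi$ at $w_m\otimes\delta_n$ is determined by its coefficient at $w_{m-1}\otimes\delta_{n-1}$. For fixed $n-m$, this leaves at most one free parameter.
\end{proof}

Put $\vartheta=(g_\pi^{-1})_{i,i+1}\gamma$. On $\mcD_\pi^{\e\eta}$ we have $\vartheta=\e_{i+1}\eta_i\gamma^\dagger\gamma$. For given $\e$, the sign of $\vartheta$ determines $\eta_i$ and hence $\eta$. So \emph{$\vartheta$ has simple non-zero eigenvalues on $\lambda_\e F_{\pi_i}$.}

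\subsection{Proof of the main theorem}

Put
\[
\sigma=(\pi_{N-1}*\cdots*\pi_1)*(\pi_{N-1}*\cdots*\pi_2)*\cdots*(\pi_{N-1}),\qquad\pi_0=\sigma*\pi_\T.
\]
By \cite{Soi91,RY01}, the representation $\pi_0$ identifies $M$ with $B(L_\sigma)\vt L^\infty(\T)$. With respect to $\tau=\Tr\otimes\int_\T$, the Haar state has as its density $Q$ a positive multiple of $|a_1(U)\cdots a_{N-1}(U)|^2$, and
\[
Q^{it}U_{kl}Q^{-it}=q^{2it(k+l-N-1)}U_{kl}.
\]
On the other hand, Proposition \ref{PropDens} gives $D^{it}Z_{kl}D^{-it}=q^{2it(l-k)}Z_{kl}$. Since $\alpha(Z_{kl})=\sum_{m,n}Z_{mn}\otimes U_{mk}^*U_{nl}$, condition \eqref{EqMod} follows. So Theorem \ref{TheoGen} provides $(P,\Gamma,\varphi)$. We take $\mcD=\mcD_{\pi_0}$ and $\theta=\theta_{\pi_0}$.

\begin{proof}[Proof of (1), apart from faithfulness, and of (2)]
Self-adjointness is Proposition \ref{PropSA}. By naturality, $1\otimes M'$ preserves $\mcD$ and commutes with $\theta$, so $\mathbf f$ is affiliated with $P$. Let $\pi$ be a normal representation. Applying naturality to the components of an embedding of $\pi$ in a multiple of $\pi_0$, we get
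\begin{equation}\label{EqExt}
\theta_\pi(f)\subseteq\wt\pi(\mathbf f).
\end{equation}
For $\pi=\pi_0*\pi_0$, this and Proposition \ref{PropTens} give (2).
\end{proof}

\begin{proof}[Proof of (3)]
By Lemmas \ref{LemTens} and \ref{LemDiag} we have $F=F_0\otimes L^2(\T)$ with $F_0=F_\sigma$, and $M'=L^\infty(\T)$ acts on the second factor. This determines $P$.

Label the factor $\pi_{j+n-1}$ in the $j$-th bracket of $\sigma$ by $(j,n)$, and write $g_{j,n}$, $\gamma_{j,n}$ and $\vartheta_{j,n}$ for its operators. The space $F_0$ is a finite direct sum, over sequences in $I$, of tensor products of the spaces in Lemma \ref{LemElem}. So it has an orthonormal basis $\mathcal B$ of product vectors. By Proposition \ref{PropTens}, the span $\mcD_0$ of $\mathcal B\otimes L^2(\T)$ lies in $\mcD$. On it, $\theta(g)$ is the ordered product of the matrices $g_{j,n}$ followed by $z=\mathrm{diag}(z_1,\ldots,z_N)$. We claim that on $\mcD_0$
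\begin{equation}\label{EqDiagonal}
\theta(f_{km})=\prod_{j\leq k,\ n\leq m}\vartheta_{j,n},\qquad\theta(a_k)=z_1\cdots z_k\prod_{j\leq k,\ n\leq N-k}\gamma_{j,n}.
\end{equation}

Factors with disjoint blocks commute, so we can regroup the product as $g'g''g'''$. Here $g'$ collects the factors with $j\leq k$ and $n>m$, the matrix $g''$ collects those with $j\leq k$ and $n\leq m$, and $g'''$ collects the remaining ones and $z$. The matrix $g'$ is block diagonal of type $(m,N-m)$, and $g'''$ is block diagonal of type $(k,N-k)$. So both drop out of $f_{km}$. The matrix $g''$ agrees with the identity outside its principal block of size $k+m$, so only $J_0=\{m+1,\ldots,m+k\}$ contributes to the sum defining $f_{km}$.

Each $\Lambda^kg_{j,n}$ is a direct sum of entries $1$ and copies of the $2$-by-$2$ block of $g_{j,n}$, and it changes the sum of the elements of an index set by at most one. In passing from $\underline k$ to $J_0$, each of the $km$ factors of $\Lambda^kg''$ must therefore raise this sum, and there is exactly one way to do so. Hence $(\Lambda^kg'')_{J_0,\underline k}$ is the product of the $\gamma_{j,n}$ occurring in $g''$. The same argument for the inverse matrix proves the first formula. For $m=N-k$, the matrices $g'$ and $g'''$ contribute the factors $1$ and $z_1\cdots z_k$ to $a_k$, which proves the second formula.

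By \eqref{EqDiagonal}, the operators in question restrict on $\mcD_0$ to direct sums of bounded normal operators. As they have formal adjoints on $\mcD$, their closures from $\mcD$ and from $\mcD_0$ coincide, and these closures are normal and injective.

Fix $\e$. By taking quotients, the eigenvalues of the $\mathbf f_{km}$ on a vector of $\mathcal B\cap\lambda_\e F_0$ determine the eigenvalues of all $\vartheta_{j,n}$. By the observation after Lemma \ref{LemElem}, these determine the tensor factors of the vector one by one from the left. So the $\lambda_\e$ and the $\mathbf f_{km}$ generate $\ell^\infty(\mathcal B)\otimes1$. Adding the $\mathbf a_k$ yields $\ell^\infty(\mathcal B)\vt L^\infty(\T)$, which is maximal abelian in $P$.
\end{proof}

\begin{proof}[Proof of (4)]
By its definition and Proposition \ref{PropDens}, the operator $\wt Q$ acts on $\mcD^{\e\eta}$ as
\[
C^{-2}|b_1^\eta\cdots b_{N-1}^\eta|^{-1}\,(|B|^{-1}\otimes Q).
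\]
Taking corner minors in \eqref{EqQR} gives, on $\mcD^{\e\eta}$,
\[
\theta(a_k)T_1'\cdots T_k'=T_{N-k+1}\cdots T_N\otimes a_k(U).
\]
Here $|T_1'\cdots T_k'|^2=|b_k^\eta|$ and $|T_{N-k+1}\cdots T_N|^2=|B_NB_{N-k}^{-1}|$, and $|B_N|$ is a scalar independent of $\e$. Hence $\|\theta(a_1\cdots a_{N-1})\xi\|^2$ is a multiple of $\langle\xi,\wt Q\xi\rangle$, with a constant independent of $\e$, $\eta$ and $\xi\in\mcD^{\e\eta}$. As $\prod_k\theta(a_k)^\dagger\theta(a_k)$ is essentially self-adjoint on $\mcD_0$, its closure is a multiple of $\wt Q$. Finally, $\wt\tau=\Tr\otimes\int_\T$.
\end{proof}

\begin{proof}[Proof of faithfulness]
Let $\mathcal J$ be the kernel of $\theta$ on the non-zero space $\mcD^{\e\eta}$. Apply \eqref{EqExt}, Proposition \ref{PropTens} and Lemma \ref{LemDiag} to the normal representations $\pi_z*\pi_0*\pi_{z'}$. This shows that $\mathcal J$ is stable under left and right translation by $\T$, and hence by the complex torus.

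The algebra $\mcO_q(SL(N))$ is noetherian, so $\mathcal J$ contains a product of its minimal primes, and these are again stable. By the classification in \cite{HL94,Jos95}, every non-zero stable prime ideal contains a lower left or an upper right corner minor. Up to non-zero scalars, these minors are the $a_k$ and the $a_k^*$, which act injectively by \eqref{EqDiagonal}. Hence $\mathcal J=0$.
\end{proof}

\begin{Rem}
By (3), the relative commutant in $P$ of the coordinate functions and the $\lambda_\e$ is abelian. We do not determine whether the coordinate functions generate the full corners $\lambda_\e\rho_\eta P\lambda_\e\rho_\eta$. They cannot generate $P$ itself, since they commute with the $\lambda_\e\rho_\eta$. The same phenomenon occurs in \cite{KK03}, where a reflection operator has to be adjoined.
\end{Rem}

\appendix
\section{Connection with measured quantum groupoids and with rank one}

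Let $(P,\Gamma,\varphi)$ be as in Definition \ref{DefQG}. Take $\ell^\infty(I)$ as the basis, with the counting measure as its weight, and embed it in $P$ through the $\lambda_\e$ and through the $\rho_\e$. The corresponding fiber product of $P$ with itself is the corner of $P\vt P$ cut out by $\Gamma(1)=\sum_\kappa\rho_\kappa\otimes\lambda_\kappa$. So \eqref{EqUnits} says that $(P,\Gamma)$ is a Hopf bimodule. The maps
\[
x\mapsto\sum_\e\varphi(\lambda_\e x\lambda_\e)\lambda_\e,\qquad x\mapsto\sum_\e\varphi(\rho_\e x\rho_\e)\rho_\e
\]
are nsf operator valued weights, and by \eqref{EqInv} they are left and right invariant respectively. Composed with the counting measure both give $\varphi$, so the two resulting modular groups commute. These are the axioms of a measured quantum groupoid \cite{Les07,Eno08}. In particular, quantum $SU(r,s)$ has a pseudo-multiplicative unitary, an antipode and a Pontryagin dual.

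For $r=s=1$, the algebra $\msA$ is the equatorial Podle\'s sphere, and $I$ has two elements. The algebras $\mcO_q(SU(\e,\e))$ and $\mcO_q(SU(\e,-\e))$ are the two components considered by Korogodsky. The symmetry $Z\mapsto-Z$ interchanges the two objects, and its fixed point algebra is the quantum projective plane, from which \cite{DC11b} obtains the quantum group of Koelink and Kustermans. Passing to this quotient is how rank one yields a group. Theorem \ref{TheoMain} keeps all the objects, and so it needs no such symmetry.

\end{document}
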